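# Cohomology of the complex crown of a semisimple symmetric space.

Claude

*Autonomous unpublished manuscript*

**Abstract:** Let $G/H$ be a semisimple symmetric space of arbitrary rank and signature, and let $D\subset G^{\mathbb C}/H^{\mathbb C}$ be its crown. We compute the cohomology of $D$ with values in the holomorphic solutions of any invariant system of differential equations of finite length. The cohomology groups are maximal globalizations of Zuckerman modules, built from the solutions of the same system on the dual Riemannian symmetric space. In degree $q=\dim K/K\cap H$ one obtains the duals of all eigenspaces on $G/H$, and every irreducible $H$-spherical unitary representation occurs as a quotient. For $q=0$ this is the holomorphic extension of eigenfunctions to the Akhiezer–Gindikin domain.

## Introduction.

Let $G/H$ be a semisimple symmetric space, viewed as a totally real submanifold of $\mathbf X=G^{\mathbb C}/H^{\mathbb C}$. One would like to recover the harmonic analysis of $G/H$ from the complex analysis of a canonical invariant neighbourhood in $\mathbf X$.

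For a Riemannian symmetric space $G/K$, this neighbourhood is the domain $\Xi$ of Akhiezer and Gindikin [AG]. It is Stein ([BHH], [GK]), the joint eigenfunctions of the invariant differential operators extend to it, and it carries the unitary spherical representations [KrS].

For an indefinite metric the question was raised by Geatti [Ge]. In rank one she constructed a natural domain and showed that it is an increasing union of $q$-complete domains, where $q$ is the number of negative directions of the metric. She also showed that for most real hyperboloids $\mathbf X$ has no proper invariant Stein subdomain. Her paper leaves open the relation between her domain and the representations of $G$. Relations of this kind are known for causal spaces, where Stein domains exist and carry part of the spectrum ([Ne], [GKO]). Gindikin has advocated the use of $\bar\partial$-cohomology beyond that case [Gi].

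In this paper we answer the question in terms of cohomology, for every rank and signature. Let $\mathfrak g=\mathfrak h\oplus\mathfrak q$ be the symmetric decomposition and $x_0$ the base point. The *crown* of $G/H$ is
$$D=G\exp(i\omega)\cdot x_0,\qquad \omega=\{X\in\mathfrak q\ :\ |\mathrm{Re}\,\lambda|<\pi/2\ \text{ for all }\lambda\in \mathrm{spec}(\mathrm{ad}_X)\}.$$
It equals $\Xi$ in the Riemannian case and Geatti's domain in rank one. In general it lies between the images of the domains (6.1) and (2.7) of [Ge].

Let $G^d/K^d$ be the non-compact Riemannian real form of $\mathbf X$. A Harish-Chandra module $V$ for $G^d$ defines an invariant system of differential equations on $\mathbf X$, with complex of holomorphic solutions $\mathcal S(V)$. Its $K^d$-finite solutions on $G^d/K^d$ form the contragredient module $V^\vee$. Our main result (Theorem 5.1) is that, for every $V$ and $j$,
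$$H^j(D,\mathcal S(V))\ \text{ is the maximal globalization of }\ R^j\Gamma(V^\vee),$$
where $\Gamma$ is the Zuckerman functor from $K\cap H$ to $K$.

This applies to the sheaf $\mathcal O_\chi$ of holomorphic joint eigenfunctions, for every eigenvalue $\chi$. Up to an orientation twist, it has the following consequences (Theorem 6.2 and Corollary 6.3).

- The dual of each eigenspace on $G/H$ is a cohomology group of $D$ in degree $q$.
- Outside an explicit family of hyperplanes, this group is $H^q(D,\mathcal O_\chi)$. If moreover $G/H$ is split, the cohomology of $\mathcal O_\chi$ vanishes in all other degrees.
- Every irreducible $H$-spherical unitary representation is, infinitesimally, a quotient of $H^q(D,\mathcal S(V))$ for an irreducible $V$.

The theorem is an analogue for symmetric spaces of the theorem of Schmid and Wong for flag domains (see [Wo]). It can also be read as a cohomological form of Flensted-Jensen's duality [FJ2], and as a geometric realization of the transfer of representations between real forms ([EPWW], [Wa]). Kashiwara and Schmid [KSd] proved that groups of this kind are maximal globalizations over any invariant semialgebraic open set. What is new here is the determination of the modules for the crown.

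The proof replaces $D$ by a Stein manifold fibred over it, following an idea of [Bu] and [EGW]. It then compares $G$ and $G^d$ through the symmetric space of $G^{\mathbb C}$, in the spirit of [FJ1].

The paper is organized as follows. Section 1 fixes the notation. In section 2 we prove an auxiliary convexity property of $\Xi$. In section 3 we construct a double fibration between $D$ and $\Xi$. In section 4 we prove a reciprocity between modules for $G$ and for $G^d$. Section 5 contains the main theorem, and section 6 the applications and an example.

## 1. Preliminaries.

We work in the setting of [Ge]. Let $G^{\mathbb C}$ be a simply connected complex semisimple group. Fix a Cartan involution $\Theta$, a conjugation $\sigma$ and a holomorphic involution $\tau$, all commuting, and put $\theta=\Theta\sigma$. The fixed groups of $\Theta,\sigma,\theta,\tau$ are connected and are denoted by $U,G,K^{\mathbb C},H^{\mathbb C}$. Set
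$$K=U\cap K^{\mathbb C},\qquad H=G\cap H^{\mathbb C},\qquad L=K\cap H,\qquad L^{\mathbb C}=K^{\mathbb C}\cap H^{\mathbb C}.$$
Write $\mathfrak g=\mathfrak k\oplus\mathfrak p=\mathfrak h\oplus\mathfrak q$ and $q=\dim\mathfrak q\cap\mathfrak k=\dim K/L$.

The dual real form $G^d$ is the fixed group of $\Theta\tau$. Its maximal compact subgroup is $K^d=U\cap H^{\mathbb C}$. Exchanging $\theta$ and $\tau$ exchanges $(G,K)$ and $(G^d,K^d)$, and leaves $L=K\cap K^d$ unchanged.

Put $g^*=\Theta(g)^{-1}$ and $P=\exp(i\mathfrak u)=\{gg^*:g\in G^{\mathbb C}\}$. Let $B$ be the Killing form and $\langle Y,Z\rangle=B(Y,Z^*)$. The Akhiezer–Gindikin domain is $\Xi=\widetilde\Xi/K^{\mathbb C}$, where
$$\widetilde\Xi=\{ge^{iA}k\ :\ g\in G,\ k\in K^{\mathbb C},\ A\in\mathfrak p,\ \|\mathrm{ad}_A\|<\pi/2\}.$$
It is open, semialgebraic and Stein. Hence so are its preimages in the affine varieties $G^{\mathbb C}$ and $G^{\mathbb C}/L^{\mathbb C}$.

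**Modules.** Let $\mathcal U$ be the enveloping algebra of $\mathfrak g^{\mathbb C}$ and $\mathcal Z$ its centre. Let $C$ be one of $K,K^d,L,\{e\}$. By a good filtration and the syzygy theorem, a finitely generated $(\mathfrak g,C)$-module has a finite resolution by projective modules
$$Q_i=\mathcal U\otimes_{\mathfrak c}E_i,\qquad E_i\text{ a finite-dimensional }C\text{-module}.\tag{1.1}$$
We write $\mathrm{Ext}_C$ for the Ext groups of $(\mathfrak g,C)$-modules, or of $(\mathfrak g\times\mathfrak g,C)$-modules when $C\subset U\times U$. We omit $C$ when it is trivial. In the second argument we allow smooth representations of $C$ on Fréchet spaces and their inductive limits.

The $K$-finite dual of a $(\mathfrak g,K)$-module $W$ is $W^\vee$, and the $K^d$-finite dual of a $(\mathfrak g,K^d)$-module $V$ is $V^\vee$. The $L$-finite dual of a $(\mathfrak g,L)$-module $M$ is $M^*$.

The Zuckerman functor $\Gamma$ is right adjoint to the forgetful functor from $(\mathfrak g,K)$-modules to $(\mathfrak g,L)$-modules. One has $R^j\Gamma=0$ for $j>q$, and ([KV], Ch. III)
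$$(R^j\Gamma M)^\vee\cong R^{q-j}\Gamma(M^*\otimes\varepsilon),\qquad \varepsilon=\det{}_{\mathfrak q\cap\mathfrak k}\colon L\to\{\pm1\}.\tag{1.2}$$
To accommodate $\varepsilon$, we carry along an arbitrary character $\delta\colon L\to\{\pm1\}$. It is trivial when $H$ is connected.

**Invariant systems.** The left and right regular actions $l,r$ make $\mathcal O_{G^{\mathbb C}}$ a sheaf of $\mathfrak g\times\mathfrak g$-modules. Let $V$ be a finitely generated $(\mathfrak g,K^d)$-module with a resolution (1.1). The maps from $Q_i$ to $\mathcal O_{G^{\mathbb C}}$ which intertwine $r$ are the sections of the homogeneous bundle on $\mathbf X$ with fibre $E_i^*$. The resolution therefore defines a complex $\mathcal S(V)$ of vector bundles and invariant differential operators on $\mathbf X$, unique up to homotopy. Cohomology with values in a complex means hypercohomology.

The next lemma lets us check isomorphisms without the compact groups. Let $\Delta L\subset K\times L$ be the diagonal.

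**Lemma 1.1.** *Let $N,M$ be $(\mathfrak g\times\mathfrak g,K\times L)$-modules.*

*(i) Let $M\to M'$ be a map of such modules. If $\mathrm{Ext}^\bullet(N,M)\to\mathrm{Ext}^\bullet(N,M')$ is bijective, so is $\mathrm{Ext}^\bullet_{K\times L}(N,M)\to\mathrm{Ext}^\bullet_{K\times L}(N,M')$.*

*(ii) Let $M\to M'$ be a map of $(\mathfrak g\times\mathfrak g,\Delta L)$-modules. If $\mathrm{Ext}^\bullet_{K\times\{e\}}(N,M)\to\mathrm{Ext}^\bullet(N,M')$ is bijective, so is $\mathrm{Ext}^\bullet_{K\times L}(N,M)\to\mathrm{Ext}^\bullet_{\Delta L}(N,M')$.*

**Proof.** Taking invariants under a finite group is exact, so we may assume $L$ connected. Let $\mathfrak c$ be $\mathfrak k\times\mathfrak l$ in (i) and $\Delta\mathfrak l$ in (ii). Let $C_1$ and $C_2$ be the cones of the cochain maps in the hypothesis and in the conclusion. The Hochschild–Serre filtration by $\mathfrak c$ gives a spectral sequence $H^a(C_2)\otimes H^b(\mathfrak c)\Rightarrow H^{a+b}(C_1)=0$. A lowest non-zero group $H^a(C_2)$ would survive, so there is none. ∎

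## 2. Geodesics in the Akhiezer–Gindikin domain.

We shall need the geodesic convexity of $\Xi$, and we include a proof. For matrices with positive definite real part it corresponds to Drury's geometric mean [Dr]. The Hessian computation below is close to the Levi form computations in [BHH] and [KrS].

For $Z\in\mathfrak g^{\mathbb C}$ put $|Z|=\max\{|\mathrm{Im}\,\lambda|:\lambda\in\mathrm{spec}(\mathrm{ad}_Z)\}$.

**Lemma 2.1.** *The exponential maps $\{|Z|<2\pi\}$ biholomorphically onto an open subset of $G^{\mathbb C}$. For $c<2\pi$, the image of $\{|Z|\le c\}$ is closed in $G^{\mathbb C}$.*

**Proof.** If $|Z|<2\pi$, then $\mathrm{ad}_Z$ has no eigenvalue in $2\pi i\mathbb Z\setminus\{0\}$. So $\exp$ is regular at $Z$, and $Z$ and $e^Z$ have the same centralizer in $\mathfrak g^{\mathbb C}$.

Suppose that $e^{Z_1}=e^{Z_2}$. The nilpotent parts agree. The semisimple parts $S_1,S_2$ commute, so they lie in a common Cartan subalgebra. Since $G^{\mathbb C}$ is simply connected, $(S_1-S_2)/2\pi i$ is in the coroot lattice. The points $y_j=\mathrm{Im}\,S_j/2\pi$ satisfy $|\alpha(y_j)|<1$ for all roots $\alpha$. Hence they are Weyl conjugate to one point of the closed fundamental alcove, lying on no affine wall. The stabilizer of such a point in the affine Weyl group is contained in the Weyl group. So the translation $y_1-y_2$ is zero, and $Z_1=Z_2$.

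Now let $e^{Z_n}\to g$ with $|Z_n|\le c$. The spectra of $\mathrm{ad}_{Z_n}$ are bounded. Along a subsequence, conjugates of the semisimple parts converge in a Cartan subalgebra. Comparing characters, the semisimple part of $g$ is $e^S$ with $|S|\le c$. Its unipotent part $e^N$ satisfies $[S,N]=0$. Thus $g=e^{S+N}$ and $|S+N|\le c$. ∎

We denote the inverse map by $\log$. The Akhiezer–Gindikin domain of $G^{\mathbb C}/U\cong P$ is the connected open set
$$\Sigma=\{s=ge^{iA}g^*\ :\ g\in G^{\mathbb C},\ A\in i\mathfrak u,\ \|\mathrm{ad}_A\|<\pi\}\subset G^{\mathbb C}.$$
One may take $g\in P$. The formulas
$$\log\big(s(s^*)^{-1}\big)=2i\,\mathrm{Ad}_gA,\qquad g^2=e^{-i\mathrm{Ad}_gA}s$$
then show that $g$ and $A$ are unique and depend smoothly on $s$. Put $\rho(s)=\|\mathrm{ad}_A\|$. By these formulas and Lemma 2.1, the set $\{\rho\le c\}$ is closed in $G^{\mathbb C}$ for $c<\pi$.

We use the complex convexity theorem of Gindikin and Krötz [GK]. It states that the Iwasawa projection extends holomorphically to the Akhiezer–Gindikin domain, and that on the orbit of $e^{iA}$ its imaginary part lies in the convex hull of the Weyl orbit of $A$. For $G^{\mathbb C}/U$ it gives the following. If $E$ is a highest root vector of a simple factor, for any Borel subalgebra, then $\langle\mathrm{Ad}_sE,E\rangle$ does not vanish on $\Sigma$ and has a continuous argument with
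$$|\arg\langle\mathrm{Ad}_sE,E\rangle|\le\rho(s).\tag{2.1}$$

**Lemma 2.2.** *Suppose that $s_t=s_0e^{tZ}\in\Sigma$ for $0\le t\le1$. Then*

*(i) $\rho(s_t)\le\max(\rho(s_0),\rho(s_1))$;*

*(ii) $|Z|\le\rho(s_0)+\rho(s_1)$.*

**Proof.** (i) The smooth functions $\rho_k(s)=\mathrm{tr}(\mathrm{ad}_A)^{2k}$ are invariant under $s\mapsto gsg^*$, and $\rho=\lim\rho_k^{1/2k}$. It suffices to show that $\rho_k$ is convex along the curves $se^{tZ}$. By invariance and continuity, we may work at $e^{iA}$ with $A$ regular in a maximal abelian subspace $\mathfrak t\subset i\mathfrak u$.

Put $\varphi(Y)=\rho_k(e^{iA/2}e^Ye^{iA/2})$. On $\mathfrak t^{\mathbb C}$ it equals $f(A+\mathrm{Im}\,Y)$, where $f=\sum_\alpha\alpha^{2k}$ is convex and Weyl invariant. The gradient $A'$ of $f$ at $A$ therefore satisfies $\alpha(A')\alpha(A)\ge0$ for every root.

For $X\in\mathfrak g^{\mathbb C}$, set $X_\pm=\mathrm{Ad}_{e^{-iA/2}}X\pm\mathrm{Ad}_{e^{iA/2}}X^*$. In the coordinate $Y$, the flow $s\mapsto e^{tX}se^{tX^*}$ has velocity $X_++\frac12[X_-,Y]+O(Y^2)$. So the derivatives of $\varphi$ at $0$ satisfy
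$$\varphi'(X_+)=0,\qquad \varphi''(X_+,Y)=-\tfrac12\varphi'([X_-,Y]).$$
Let $E$ be a root vector for $\alpha$. Put $F=E+E^*$, $F'=E-E^*$ and $a=\alpha(A)/2\in\,]-\pi/2,\pi/2[$. Then
$$(X_+,X_-)=(2\cos a\,F,\,-2i\sin a\,F')\ \text{ for }X=F,\qquad (X_+,X_-)=(-2i\sin a\,F,\,2\cos a\,F')\ \text{ for }X=F'.$$
Hence $\varphi'$ vanishes on the root spaces, and $\varphi'(Y)=\mathrm{Im}\,B(A',Y)$. Since $B(A',[F',Y])=\alpha(A')B(F,Y)$, we obtain
$$\varphi''(F,Y)=\tfrac12\alpha(A')\tan a\ \mathrm{Re}\,B(F,Y),\qquad \varphi''(iF,Y)=\tfrac12\alpha(A')\cot a\ \mathrm{Im}\,B(F,Y).$$
Thus $\varphi''$ is block diagonal with non-negative blocks.

(ii) Choose a Borel subalgebra containing $Z$ for which the imaginary part of the semisimple part of $Z$ is dominant. For some highest root vector $E$ one has $[Z,E]=\beta E$ with $\mathrm{Im}\,\beta=|Z|$. Then $\langle\mathrm{Ad}_{s_t}E,E\rangle=e^{t\beta}\langle\mathrm{Ad}_{s_0}E,E\rangle$, and (2.1) gives the claim. ∎

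**Proposition 2.3.** *(i) If $s_0,s_1\in\Sigma$, then $s_1=s_0e^Z$ with $|Z|<2\pi$, and $s_0e^{tZ}\in\Sigma$ for $0\le t\le1$.*

*(ii) If $g,g'\in\widetilde\Xi$, then $g'K^{\mathbb C}=ge^\zeta K^{\mathbb C}$ for a unique $\zeta\in\mathfrak p^{\mathbb C}$ with $|\zeta|<\pi$. This element depends holomorphically on $g'$, and $ge^{t\zeta}\in\widetilde\Xi$ for $0\le t\le1$.*

**Proof.** (i) The pairs $(s_0,s_1)$ with this property form a non-empty open subset of $\Sigma\times\Sigma$. Consider a sequence of them converging in $\Sigma\times\Sigma$. By Lemma 2.2(ii) and Lemma 2.1, the logarithms converge to some $Z$ with $|Z|<2\pi$. By Lemma 2.2(i), the curves stay in a closed set $\{\rho\le c\}\subset\Sigma$. So the subset is also closed, and $\Sigma$ is connected.

(ii) The map $gK^{\mathbb C}\mapsto g\theta(g)^{-1}$ is injective. It sends $\Xi$ onto $\{s\in\Sigma:\theta(s)=s^{-1}\}$, by the uniqueness of the decomposition $s=ge^{iA}g$ with $g\in P$. By (i),
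$$g'\theta(g')^{-1}=ge^{2\zeta}\theta(g)^{-1},\qquad |\zeta|<\pi,$$
and $ge^{2t\zeta}\theta(g)^{-1}\in\Sigma$. Since $\theta(e^{2\zeta})=e^{-2\zeta}$, Lemma 2.1 gives $\theta\zeta=-\zeta$. The statement follows. ∎

## 3. A double fibration.

Set $\mathbf Y=\widetilde\Xi/L^{\mathbb C}$ and consider the natural maps
$$\mathbf X\ \xleftarrow{\ \mu\ }\ \mathbf Y\ \longrightarrow\ \Xi .$$

**Proposition 3.1.** *The image of $\mu$ is $D$, and the fibres of $\mu\colon\mathbf Y\to D$ are contractible. In particular $D$ is open and semialgebraic.*

**Proof.** Let $X\in\omega$. An element $X'$ of minimal norm in the closure of $\mathrm{Ad}_HX$ satisfies $[X',\theta X']=0$, as one sees by differentiating along $\mathfrak h\cap\mathfrak p$. So $X'=A+T$ with commuting $A\in\mathfrak p$ and $T\in\mathfrak k$. Since $X'$ and $X$ have the same spectrum, $\|\mathrm{ad}_A\|<\pi/2$ and $e^{iX'}\in\widetilde\Xi$. The set $\widetilde\Xi x_0$ is open and $G$-invariant, so it contains $e^{iX}x_0$. Hence $D\subset\widetilde\Xi x_0$.

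Conversely, let $g=g_0e^{iA}k\in\widetilde\Xi$. Put $y=g\tau(g)^{-1}$, $\eta=y\sigma(y)^{-1}$ and $m=k\tau(k)^{-1}$. Then
$$\eta=g_0e^{iA}\,\big(me^{-2i\tau A}m^*\big)\,e^{iA}g_0^{-1}.$$
This is conjugate to $s_0^{-1}s_1$, where $s_0=e^{-2iA}$ and $s_1=me^{-2i\tau A}m^*$ lie in $\Sigma$. By Proposition 2.3(i), $\eta=e^{4iX}$, where all eigenvalues of $\mathrm{ad}_X$ satisfy $|\mathrm{Re}\,\lambda|<\pi/2$. The element $X$ depends continuously on $g$.

Both $\sigma$ and $\tau_g=\mathrm{Ad}_y\circ\tau$ invert $\eta$. By Lemma 2.1, $X\in\mathfrak g$ and $\tau_gX=-X$. For $g'=e^{-iX}g$, the element $g'\tau(g')^{-1}=e^{-2iX}y$ is then fixed by $\sigma$. So $g'x_0$ is a real point of $\mathbf X$. Since $\widetilde\Xi$ is connected and $G/H$ is a component of the set of real points, $g'x_0=g_1x_0$ with $g_1\in G$. Finally $\tau_{g_1}X=\tau_{g'}X=-X$. Thus $X_1=\mathrm{Ad}_{g_1}^{-1}X$ lies in $\omega$, and $gx_0=g_1e^{iX_1}x_0\in D$.

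The fibre of $\mu$ over $gx_0$ is $\Xi\cap gH^{\mathbb C}K^{\mathbb C}/K^{\mathbb C}$. Write a point of it as $ge^\zeta K^{\mathbb C}$, as in Proposition 2.3(ii). Then $e^{2\zeta}=h\theta(h)^{-1}$ for some $h\in H^{\mathbb C}$, so $\tau\zeta=\zeta$ by Lemma 2.1. The fibre is therefore homeomorphic to
$$\{\zeta\in(\mathfrak h\cap\mathfrak p)^{\mathbb C}\ :\ |\zeta|<\pi,\ ge^\zeta\in\widetilde\Xi\},$$
which is starlike. ∎

The character $\delta$ defines a local system on $\mathbf Y$. By Proposition 3.1 it descends to a $G$-equivariant local system $\mathbb C_\delta$ on $D$. We write $\mathcal S(V)_\delta=\mathcal S(V)\otimes\mathbb C_\delta$.

**Proposition 3.2.** *For every finitely generated $(\mathfrak g,K^d)$-module $V$ there is a $G$-equivariant isomorphism*
$$H^j(D,\mathcal S(V)_\delta)\cong\mathrm{Ext}^j_L\big(V\otimes\delta,\mathcal O(\widetilde\Xi)\big),$$
*where Ext is taken for the action $r$. It is compatible with $l(\mathfrak g)$ and with the projections onto $K$-types. In particular $H^j(D,\mathcal O)\cong H^j(\mathfrak h,L;\mathcal O(\widetilde\Xi))$.*

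**Proof.** The map $\mu$ is a submersion with contractible fibres. So the left side is $H^j(\mathbf Y,\mu^{-1}\mathcal S(V)_\delta)$ ([KSa], Prop. 3.3.9).

A resolution (1.1) of $V\otimes\delta$ over $L$ defines a complex $\mathcal S'$ of homogeneous bundles on $\mathbf Y$. Mapping it to the resolution over $K^d$ gives a morphism $\mu^{-1}\mathcal S(V)_\delta\to\mathcal S'$. To see that this is a quasi-isomorphism, it suffices to treat $V=\mathcal U\otimes_{\mathfrak h}E$. One may then use the resolution $\mathcal U\otimes_{\mathfrak l}(\Lambda^\bullet(\mathfrak h/\mathfrak l)\otimes E\otimes\delta)$. For this choice $\mathcal S'$ is the relative holomorphic de Rham complex of $\mu$, and the Poincaré lemma applies.

Since $\mathbf Y$ is Stein, the cohomology of $\mathcal S'$ is computed by global sections. This gives the right side. On Dolbeault resolutions all these maps are continuous and equivariant, which gives the compatibilities. ∎

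## 4. A reciprocity between the two real forms.

Throughout this section, $W$ is a finitely generated $(\mathfrak g,K)$-module, $V$ is a finitely generated $(\mathfrak g,K^d)$-module, and *at least one of them has finite length*. We pair $W$ with $l$ and $V$ with $r$.

Let $\nu\colon G^{\mathbb C}\to G^{\mathbb C}/K^{\mathbb C}$ be the projection and $o=\nu(e)$. Choose a finite free resolution $F_\bullet$ of $W\boxtimes V$, and define complexes of sheaves
$$\mathcal F=\mathrm{Hom}_{\mathfrak g\times\mathfrak g}(F_\bullet,\mathcal O_{G^{\mathbb C}}),\qquad \mathcal F'=R\nu_*\mathcal F.$$
Consider also the $(\mathfrak g\times\mathfrak g,K\times L)$-modules
$$M_1=(\nu_*\mathcal O)_o,\qquad M_2=\mathbb C[G^{\mathbb C}]\otimes\mathcal O_o,\qquad M_3=\mathbb C[G^{\mathbb C}]\otimes\widehat{\mathcal O}_o .$$
The tensor products are over $\mathbb C[G^{\mathbb C}/K^{\mathbb C}]$, and $\widehat{\mathcal O}_o$ is the ring of formal power series at $o$.

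A covector on $G^{\mathbb C}$ or $G^{\mathbb C}/K^{\mathbb C}$ has a *moment* $\xi\in\mathfrak g^{\mathbb C}$: its value on the vector field generated by left translation by $Z$ is $\mathrm{Re}\,B(\xi,Z)$.

**Lemma 4.1.** *(i) Covectors in the microsupport of $\mathcal F$ have nilpotent moments. Covectors in the microsupport of $\mathcal F'$ have nilpotent moments lying in $\mathfrak p^{\mathbb C}$.*

*(ii) The maps $M_1\leftarrow M_2\to M_3$ induce isomorphisms on $\mathrm{Ext}^\bullet(W\boxtimes V,\,\cdot\,)$.*

**Proof.** Let $\mathcal D$ be the ring of algebraic differential operators on $G^{\mathbb C}$. We use the following known facts.

(a) A finitely generated $\mathcal D$-module which is $K^{\mathbb C}\times H^{\mathbb C}$-equivariant and locally $\mathcal Z$-finite is regular holonomic ([Li], extending [Gin]).

(b) Algebraic direct images preserve regular holonomic complexes, and on such complexes they commute with the de Rham functor ([HTT], Chs. 6, 7).

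(c) For a regular holonomic complex, convergent and formal power series give the same de Rham cohomology at a point ([HTT], §7.3).

(d) The microsupport of the de Rham complex lies in the characteristic variety ([KSa], Thm. 11.3.3).

The complex $N=\mathrm{Hom}_{\mathfrak g\times\mathfrak g}(F_\bullet,\mathcal D)$ consists of free right $\mathcal D$-modules, and $\mathcal F=N\otimes_{\mathcal D}\mathcal O$ is its de Rham complex. Its cohomology modules are successive extensions of subquotients of the modules
$$T=\mathrm{Tor}_j^{\mathfrak g\times\mathfrak g}(W'\boxtimes V',\mathcal D),\qquad W'=\mathrm{Ext}^a(W,\mathcal U),\quad V'=\mathrm{Ext}^b(V,\mathcal U).$$
By (1.1), the right modules $W',V'$ satisfy the same hypotheses as $W,V$.

The group $K^{\mathbb C}\times H^{\mathbb C}$ acts on the Koszul complex computing $T$, and Cartan's homotopy formula shows that $T$ is equivariant. Moreover $T$ is a subquotient of a sum of copies of $V'\otimes_{\mathcal U}\mathcal D\cong V'\otimes\mathbb C[G^{\mathbb C}]$. If $V'$ has finite length, this module is locally $\mathcal Z$-finite, because tensoring with a finite-dimensional module preserves $\mathcal Z$-finiteness. The same argument applies if $W'$ has finite length. By (a), $N$ is regular holonomic.

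The cohomology of the direct image $\nu_+N$ is built from the homology groups $H_b(r(\mathfrak k),H^a(N))$. Like the cohomology of $N$, it is therefore locally finite under $\mathcal Z$ and under $l(\mathfrak k)$. Taking symbols, the moments of characteristic covectors are nilpotent and orthogonal to $\mathfrak k^{\mathbb C}$. Now (b) and (d) give (i).

For (ii), note that $N\otimes_{\mathcal D}M_i$ computes $\mathrm{Ext}^\bullet(W\boxtimes V,M_i)$. For $i=1$ this complex is $\mathcal F'_o$. For $i=2$ and $i=3$ it is the de Rham complex of $\nu_+N$ with coefficients in $\mathcal O_o$ and in $\widehat{\mathcal O}_o$. So (ii) follows from (b) and (c). ∎

**Lemma 4.2.** *The restriction maps $R\Gamma(\widetilde\Xi,\mathcal F)\to\mathcal F'_o$ and $R\Gamma(\widetilde\Xi,\mathcal F)\to R\Gamma(GK^{\mathbb C},\mathcal F)$ on derived sections are isomorphisms.*

**Proof.** By Proposition 2.3(ii), the chart $\zeta\mapsto e^\zeta o$ identifies $\Xi$ with a starlike open subset of $\{\zeta\in\mathfrak p^{\mathbb C}:|\zeta|<\pi\}$. It identifies $G/K$ with $\mathfrak p$.

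Let $\xi$ be the moment of a covector at $e^\zeta o$ in the microsupport of $\mathcal F'$. Then $\xi\in\mathfrak p^{\mathbb C}\cap\mathrm{Ad}_{e^\zeta}\mathfrak p^{\mathbb C}$. So $e^{2\zeta}$ centralizes $\xi$, and hence $[\zeta,\xi]=0$. Since $\xi$ is nilpotent, $B(\zeta,\xi)=0$. Thus the microsupport annihilates the radial vector field. By [KSa], Props. 5.4.5 and 2.7.8, the restriction of $\mathcal F'$ to $\Xi\setminus\{o\}$ is pulled back from the sphere of directions.

It follows that all punctured starlike neighbourhoods of $o$ in $\Xi$ have the same cohomology. By excision, the same holds for the unpunctured ones. Passing to the limit gives $R\Gamma(\Xi,\mathcal F')\cong\mathcal F'_o$, which is the first assertion. The same argument applies in $\mathfrak p$, so
$$R\Gamma(\Xi,\mathcal F')\ \xrightarrow{\ \sim\ }\ R\Gamma(G/K,\mathcal F').$$

Let $i$ denote the inclusion of $G/K$ and also that of $GK^{\mathbb C}=\nu^{-1}(G/K)$. It remains to show that $i^{-1}R\nu_*\mathcal F\to R\nu_*i^{-1}\mathcal F$ is an isomorphism, although $\nu$ is not proper. The moments of the conormal vectors to both submanifolds lie in $i\,\mathrm{Ad}_G\mathfrak p$, so they are semisimple. By Lemma 4.1(i), the inclusions are non-characteristic for $\mathcal F'$ and $\mathcal F$. Hence on both complexes the Thom class identifies $i^{-1}$ with $i^![\dim\mathfrak p]$ ([KSa], Prop. 5.4.13). The functor $i^!$ commutes with $R\nu_*$, and the claim follows. ∎

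Let $\mathcal A(P)$ be the space of real analytic functions on $P$. Since $P$ is totally real of maximal dimension in $G^{\mathbb C}$, these are the germs of holomorphic functions along $P$. So $\mathcal A(P)$ is a $(\mathfrak g\times\mathfrak g,\Delta L)$-module.

**Proposition 4.3.** *There are isomorphisms, natural in $W$ and $V$,*
$$\mathrm{Ext}^j_L(V\otimes\delta,W^\vee)\ \cong\ \mathrm{Ext}^j_{K\times L}\big(W\boxtimes V\otimes\delta,\mathcal O(\widetilde\Xi)\big)\ \cong\ \mathrm{Ext}^j_{\Delta L}\big(W\boxtimes V\otimes\delta,\mathcal A(P)\big).$$

**Proof.** *The first isomorphism.* Since $\widetilde\Xi$ is Stein, Lemmas 4.2 and 4.1(ii) show that the maps
$$\mathcal O(\widetilde\Xi)\to M_1\leftarrow M_2\to M_3$$
induce isomorphisms on $\mathrm{Ext}^\bullet(W\boxtimes V,\,\cdot\,)$. By Lemma 1.1(i), we may replace $\mathcal O(\widetilde\Xi)$ by $M_3$ in the middle group.

Now $M_3$ is the space of right $K$-finite formal power series at $e\in G^{\mathbb C}$. So evaluation at $e$ gives $\mathrm{Hom}_{\mathfrak g,K}(Q,M_3)=Q^\vee$ for every finitely generated $(\mathfrak g,K)$-module $Q$. The functor $Q\mapsto Q^\vee$ is exact. Applying it to a resolution of $W$ gives the first isomorphism.

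*The second isomorphism.* By Mostow's theorem [Mo], the map $(T,Y)\mapsto e^{iT}e^Ye^{iT}$ is a homeomorphism of $\mathfrak k\times\mathfrak p$ onto $P$. For $p=e^{iT}e^Ye^{iT}$ put $k_p=e^{-iT}$. Since $GK^{\mathbb C}\cong K\times\exp\mathfrak p\times\exp i\mathfrak k$, the map
$$P\longrightarrow K\backslash GK^{\mathbb C},\qquad p\mapsto Kk_pp,\tag{4.1}$$
is a homeomorphism. It commutes with the projections to $K^{\mathbb C}\backslash G^{\mathbb C}$.

The group $K^{\mathbb C}$ acts on the left $K$-finite functions $f\in\mathcal O(\widetilde\Xi)$. Let $\kappa f\in\mathcal A(P)$ be the function whose germ at $p$ is
$$g\mapsto (l(k_p)f)(k_pg).$$
This germ does not change when $k_p$ is moved slightly, so $\kappa f$ is well defined. The map $\kappa$ commutes with $\mathfrak g\times\mathfrak g$ and $\Delta L$. By Lemma 1.1(ii), it suffices to prove that the induced map
$$\mathrm{Ext}^\bullet_{K\times\{e\}}\big(W\boxtimes V,\mathcal O(\widetilde\Xi)\big)\longrightarrow\mathrm{Ext}^\bullet\big(W\boxtimes V,\mathcal A(P)\big)\tag{4.2}$$
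is bijective. By Grauert's vanishing theorem for real analytic functions, the target is $H^\bullet(P,\mathcal F)$.

Resolve $W$ by (1.1) over $K$, and $V$ by free modules. By the Poincaré lemma along the left cosets $K^{\mathbb C}g$, the complex $\mathcal F$ is quasi-isomorphic to the inverse image of the resulting complex of homogeneous bundles on $K^{\mathbb C}\backslash G^{\mathbb C}$. Let $\mathcal F_K$ be the inverse image of that complex on $K\backslash\widetilde\Xi$, and let $\pi\colon\widetilde\Xi\to K\backslash\widetilde\Xi$ be the projection.

Each term of $\mathcal F_K$ has the form $(\pi_*\mathcal O\otimes E^*)^K$, a direct summand of $\pi_*\mathcal O\otimes E^*$. The fibres of $\pi$ are compact and totally real, so $R^b\pi_*\mathcal O=0$ for $b>0$. As $\widetilde\Xi$ is Stein, the terms of $\mathcal F_K$ are acyclic. Hence the source of (4.2) is $H^\bullet(K\backslash\widetilde\Xi,\mathcal F_K)$. By (4.1) and the definition of $\kappa$, the map (4.2) is the restriction
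$$H^\bullet(K\backslash\widetilde\Xi,\mathcal F_K)\longrightarrow H^\bullet(K\backslash GK^{\mathbb C},\mathcal F_K).$$
Let $I^a$ be the relative cohomology groups of this pair. The Leray spectral sequence of $\pi$ reads
$$I^a\otimes H^b(K)\ \Rightarrow\ H^{a+b}(\widetilde\Xi,GK^{\mathbb C};\mathcal F).$$
The abutment is zero by Lemma 4.2. A lowest non-zero $I^a$ would survive, so all $I^a$ vanish. ∎

**Theorem 4.4.** *There is an isomorphism, natural in $W$ and $V$,*
$$\mathrm{Ext}^j_L(V\otimes\delta,W^\vee)\cong\mathrm{Ext}^j_L(W,V^\vee\otimes\delta).$$

**Proof.** Apply Proposition 4.3 to $G$, and then to $G^d$ with the roles of $W$ and $V$ exchanged. The space $P$ and the group $L$ are the same in both cases. Inversion preserves $P$, commutes with $\Delta L$ and exchanges $l$ and $r$. So it identifies the two groups with values in $\mathcal A(P)$. ∎

**Remark 4.5.** For $L$-finite duals this symmetry would be formal. Here the two duals are taken with respect to different groups, $K$ and $K^d$. A related real analytic description of the contragredient, on the flag manifold, is due to Barlet and Kashiwara [BK].

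## 5. The cohomology of the crown.

The maximal globalization of a Harish-Chandra module $M$ for $G$ is the Fréchet representation $\mathrm{Hom}_{\mathfrak g,K}(M^\vee,C^\infty(G))$. We give cohomology groups the topology coming from the Dolbeault resolution, and denote $K$-finite vectors by a subscript $K$.

We use the following case of the finite length criterion of Kashiwara and Schmid for invariant systems ([KSd]; see also [Ka], §§8–9).

*Let $V$ be a $(\mathfrak g,K^d)$-module of finite length, $O\subset\mathbf X$ a $G$-invariant semialgebraic open set, and $\mathcal L$ an equivariant local system on $O$. Then $H^j(O,\mathcal S(V)\otimes\mathcal L)$ is Hausdorff, and it is the maximal globalization of a Harish-Chandra module.*

The criterion applies because $\mathcal Z$ acts on the system through a finite-dimensional quotient, and a Borel subgroup has finitely many orbits on $\mathbf X$.

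**Theorem 5.1.** *Let $G/H$ be a semisimple symmetric space with crown $D$, and let $V$ be a $(\mathfrak g,K^d)$-module of finite length. For every $j$ and $\delta$, the space $H^j(D,\mathcal S(V)_\delta)$ is Hausdorff and is the maximal globalization of the Harish-Chandra module*
$$H^j(D,\mathcal S(V)_\delta)_K\ \cong\ R^j\Gamma(V^\vee\otimes\delta).$$
*In particular it vanishes for $j>q$.*

**Proof.** By Proposition 3.1 and the criterion above, it remains to identify the $K$-finite vectors. Let $W=\mathcal U\otimes_{\mathfrak k}E$, with $E$ a finite-dimensional $K$-module. This is a projective $(\mathfrak g,K)$-module. Using in turn Proposition 3.2, Proposition 4.3, Theorem 4.4 and the adjunction defining $\Gamma$, we obtain
$$\begin{aligned}\mathrm{Hom}_{\mathfrak g,K}\big(W,H^j(D,\mathcal S(V)_\delta)_K\big)&\cong\mathrm{Ext}^j_{K\times L}\big(W\boxtimes V\otimes\delta,\mathcal O(\widetilde\Xi)\big)\\&\cong\mathrm{Ext}^j_L(V\otimes\delta,W^\vee)\\&\cong\mathrm{Ext}^j_L(W,V^\vee\otimes\delta)\\&\cong\mathrm{Hom}_{\mathfrak g,K}\big(W,R^j\Gamma(V^\vee\otimes\delta)\big).\end{aligned}$$
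These isomorphisms are natural for all $(\mathfrak g,K)$-maps between such modules $W$. These modules form a family of finitely generated projective generators of the category of $(\mathfrak g,K)$-modules. By Yoneda's lemma the two modules are isomorphic. ∎

## 6. Eigenfunctions and spherical representations.

The algebra $\mathbb D$ of invariant differential operators on $\mathbf X$ is a polynomial algebra, finite over the image of $\mathcal Z$. Choose generators $u_1,\dots,u_n$, where $n$ is the rank, whose symbols $p_1,\dots,p_n$ generate $S(\mathfrak q^{\mathbb C})^{H^{\mathbb C}}$. The symbols form a regular sequence defining the nilpotent cone [KR].

For a character $\chi$ of $\mathbb D$, put
$$V_\chi=\mathcal U\Big/\Big(\mathcal U\mathfrak h+\sum_i\mathcal U\,(u_i-\chi(u_i))\Big).$$
This is a $(\mathfrak g,K^d)$-module of finite length, and $\mathcal S(V_\chi)$ is the Koszul complex of the operators $u_i-\chi(u_i)$ on $\mathcal O_{\mathbf X}$. A submanifold through $x_0$ whose conormal space is a Cartan subspace is non-characteristic, and the induced system is free. By the Cauchy–Kovalevskaya–Kashiwara theorem and homogeneity, $\mathcal S(V_\chi)$ is a resolution of the sheaf $\mathcal O_\chi$ of holomorphic $\chi$-eigenfunctions.

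Let $\mathcal E_\chi(G/H)$ be the space of $K$-finite smooth $\chi$-eigenfunctions on $G/H$. Let $\chi^*$ be the composition of $\chi$ with the formal transpose.

**Lemma 6.1.** *One has $\mathcal E_\chi(G/H)\cong\Gamma(V_\chi^*)\cong\big(R^q\Gamma(V_\chi\otimes\varepsilon)\big)^\vee$. In particular $\mathcal E_\chi(G^d/K^d)\cong V_\chi^\vee$.*

**Proof.** The second isomorphism is (1.2). With Theorem 5.1, it shows that $\Gamma(V_\chi^*)$ has finite length.

By ellipticity, $K$-finite and $\mathcal Z$-finite functions are real analytic. So the Taylor series at $x_0$ embeds $\mathcal E_\chi(G/H)$ in $\Gamma(V_\chi^*)$. Conversely, evaluation on the generator of $V_\chi$ is an $(\mathfrak h,L)$-invariant linear form $\eta$ on $\Gamma(V_\chi^*)$. By the automatic continuity theorem [BD], such a form extends continuously to the smooth globalization. For $w\in\Gamma(V_\chi^*)$, the function $g\mapsto\eta(g^{-1}w)$ on $G/H$ is real analytic and has Taylor series $w$. Hence it lies in $\mathcal E_\chi(G/H)$. ∎

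Call $\chi$ *simple* if $\mathcal E_\chi(G^d/K^d)$ is irreducible. By Helgason's criterion [He], this means $e(\lambda)e(-\lambda)\neq0$, where $\lambda$ is the parameter of $\chi$ and $e^{-1}$ is the denominator of the $c$-function of $G^d/K^d$. The condition excludes only a locally finite union of hyperplanes, and it holds for all imaginary $\lambda$. Call $G/H$ *split* if $\mathfrak q\cap\mathfrak p$ contains a Cartan subspace of $\mathfrak q$.

**Theorem 6.2.** *(i) For every $\chi$ and $j$, the space $H^j(D,\mathcal O_\chi)$ is the maximal globalization of $R^j\Gamma(\mathcal E_\chi(G^d/K^d))$.*

*(ii) For every $\chi$, the space $H^q(D,\mathcal S(V_\chi^\vee)_\varepsilon)$ is the maximal globalization of $\mathcal E_\chi(G/H)^\vee$.*

*(iii) If $\chi$ is simple, then $H^q(D,\mathcal O_\chi\otimes\mathbb C_\varepsilon)$ is the maximal globalization of $\mathcal E_{\chi^*}(G/H)^\vee$.*

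*(iv) If $\chi$ is simple and $G/H$ is split, then $H^j(D,\mathcal O_\chi\otimes\mathbb C_\delta)\ne0$ if and only if $j=q$.*

**Proof.** Statements (i) and (ii) follow from Theorem 5.1 and Lemma 6.1.

(iii) The module $V_\chi^\vee$ is irreducible and has a $K^d$-fixed vector, on which $\mathbb D$ acts by $\chi^*$. So it is a quotient of $V_{\chi^*}$. Both modules have the $K^d$-types of $S(\mathfrak q^{\mathbb C})/(p_1,\dots,p_n)$, with finite multiplicities. Hence $V_\chi^\vee\cong V_{\chi^*}$, and (iii) follows from (ii) for $\chi^*$.

(iv) The symmetric pair $(\mathfrak l\oplus(\mathfrak q\cap\mathfrak p),\mathfrak l)$ has rank $n$, so its nilpotent cone has codimension $n$ in $(\mathfrak q\cap\mathfrak p)^{\mathbb C}$ [KR]. Therefore $p_1,\dots,p_n$ and a basis of $\mathfrak q\cap\mathfrak k$ form a regular sequence. It follows that $\mathrm{gr}\,V_{\chi^*}$ is free over $S((\mathfrak q\cap\mathfrak k)^{\mathbb C})$. As a $(\mathfrak k,L)$-module, then,
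$$V_{\chi^*}\cong\mathcal U(\mathfrak k^{\mathbb C})\otimes_{\mathfrak l}\mathcal H,\qquad \mathcal H=S((\mathfrak q\cap\mathfrak p)^{\mathbb C})/(p_1,\dots,p_n).$$
This module is projective, so its $L$-finite dual is acyclic for $\Gamma$, and so is any twist of that dual. By (1.2), $R^j\Gamma(V_{\chi^*}\otimes\delta)$ vanishes for $j\ne q$. For $j=q$ it has the $K$-types of
$$\mathrm{Ind}_L^K(\mathcal H\otimes\delta\varepsilon),\tag{6.1}$$
which is non-zero. Since $V_\chi^\vee\cong V_{\chi^*}$, Theorem 5.1 gives (iv). ∎

Call an irreducible Harish-Chandra module *$H$-spherical* if it embeds in $C^\infty(G/H)$.

**Corollary 6.3.** *Let $W$ be irreducible and $H$-spherical. Then $W^\vee$ is a quotient of $H^q(D,\mathcal S(V)_\varepsilon)_K$ for some irreducible $V$. If $W$ is unitary, the same holds for $W$ itself. This includes all discrete series of $G/H$.*

**Proof.** The commutative algebra $\mathbb D$ acts locally finitely on $\mathrm{Hom}_{\mathfrak g,K}(W,C^\infty(G/H))$. So $W\subset\mathcal E_\chi(G/H)$ for some $\chi$. By Lemma 6.1, $W^\vee$ is a quotient of $R^q\Gamma(V_\chi\otimes\varepsilon)$. The functor $R^q\Gamma$ is right exact, so $W^\vee$ is a quotient of $R^q\Gamma(S\otimes\varepsilon)$ for some composition factor $S$ of $V_\chi$. Take $V=S^\vee$ in Theorem 5.1.

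If $W$ is unitary, then $W^\vee\cong\overline W$ is also $H$-spherical, and the first statement applies to it. ∎

**Remark 6.4.** For $q=0$, Theorem 6.2(i) says that $H^0(\Xi,\mathcal O_\chi)$ is the full eigenspace on $G/K$. This is the classical extension theorem. For split $G/H$ and generic $\chi$, Oshima's Poisson transform [O] identifies $\mathcal E_\chi(G/H)$ and $\mathcal E_{\chi^*}(G/H)^\vee$ with the same sum of principal series. In that case Theorem 6.2(iii) realizes the eigenspace itself in degree $q$.

**Example 6.5.** *The real hyperboloids.* Let $a,b\ge3$ and $G=\mathrm{Spin}_0(a,b)$. By [Ge], Example 5.7,
$$\mathbf X=\Big\{\sum_{j\le a}z_j^2-\sum_{j>a}z_j^2=-1\Big\}\subset\mathbb C^{a+b},\qquad D=\Big\{z\in\mathbf X:\ \sum_{j\le a}|z_j|^2-\sum_{j>a}|z_j|^2<1\Big\},$$
and $D$ is not Stein. Here $q=b-1$, the space is split, and $\varepsilon$ is trivial. The dual space is the real hyperbolic space of dimension $a+b-1$. A character $\chi$ is simple unless the eigenvalue of the Laplacian, for curvature $-1$, is $k(k+a+b-2)$ with $k\in\{0,1,2,\dots\}$.

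For simple $\chi$, the sheaf $\mathcal O_\chi$ has cohomology on $D$ only in degree $b-1$. In particular no non-zero $\chi$-eigenfunction is holomorphic on $D$. The group $H^{b-1}(D,\mathcal O_\chi)$ is dual to the eigenspace on the hyperboloid. By (6.1), it contains each $K$-type of $L^2(S^{a-1}\times S^{b-1})$ exactly once.
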